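\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\der}{\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sep}{\mathrm{sep}}

\begin{document}

\title[On Vojta's conjectures in characteristic $p$]
{On Vojta's conjectures for abelian varieties in characteristic $p$, greatest common divisors, and intersection multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety with no isotrivial factor over the function field $K$ of a curve in characteristic $p>0$. We prove that the intersection number of a point $P\in A(K)$ with a fixed subscheme of codimension at least two is at most $\ep h(P)$, for all $P$ outside a proper closed subset. This is the characteristic $p$ analogue of the gcd conjecture of Vojta and Silverman.

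We also prove a characteristic $p$ form of Vojta's general $abc$ conjecture for $A$. Apart from a contribution $\ep h(P)$, every intersection multiplicity of $P$ with a reduced divisor is one of $1,p,\dots,p^m$, where $m$ does not depend on $P$. The powers of $p$ cannot be omitted in general, and we give a condition under which only multiplicity $1$ remains. The inequality extends to tame covers of $A$.
\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}
\label{sec intro}

Vojta's conjectures \cite{Vj1,Vj2} make two predictions about rational points of an abelian variety. The first, made explicit in \cite{Si3}, is that a sufficiently general point meets a subvariety of codimension at least two very little in comparison with its height. The second is that it meets a reduced divisor almost always transversally. They are known as the gcd conjecture and the general $abc$ conjecture.

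\smallskip

In \cite{Ya,NWY}, both statements were proved for holomorphic curves. Over function fields of characteristic zero, the multiplicities were bounded uniformly in \cite{Bu} when the trace is zero, and gcd and $abc$ inequalities were recently obtained in \cite{Ga} with the help of complex analysis. For recent work over number fields see \cite{Bl}.

\smallskip

In characteristic $p$, Frobenius produces unbounded multiplicities and large common divisors. In \cite{Vo}, distances and integral points were studied on sufficiently general abelian varieties. In \cite{Hr}, the distance to a subvariety was compared with the distance to the cosets that it contains. In \cite{Sc}, multiplicities were bounded uniformly in the place, for points that are not $p$-adically close to the divisor. In \cite{UV}, tangencies of sections of elliptic surfaces were bounded.

\smallskip

In \cite{CZ}, common divisors were estimated on $\mathbb G_m^2$ in characteristic $p$. In \cite{Si2}, it was asked whether the common divisor of the $n$-th terms of two elliptic divisibility sequences over $\mathbb F_q(T)$ can have degree of the trivial order $n^2$.

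\smallskip

In this paper we prove both of Vojta's predictions in characteristic $p$ for all abelian varieties with no isotrivial factor. The gcd inequality holds in its usual form. The $abc$ inequality is false in its usual form, and it becomes true once bounded powers of $p$ are admitted as multiplicities. We make no assumption on $p$, the $p$-rank, the reduction, or the singularities of the divisor.

\smallskip

The proofs use points whose coordinates are $p^s$-th powers, and so are constants for the Hasse derivatives of order less than $p^s$. The construction of an auxiliary divisor through the jets of a subvariety of codimension two is adapted from \cite{Ya,NWY}. The passage from the Mordell--Lang theorem to an inequality between distances follows \cite{Hr,Sc}.

\subsection{Heights and multiplicities}
\label{sec heights}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $C$ be a smooth projective connected curve over $k$, and let $K=k(C)$. The letter $v$ denotes a closed point of $C$. The case of a global function field reduces to $k=\overline{\mathbb F}_p$.

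Let $X$ be a projective variety over $K$ and $Y\subset X$ a closed subscheme. Choose a projective model of $X$ over $C$. A point $P\in X(K)\setminus Y$ is a section of the model. Let $\la_v(Y,P)\in\Z_{\geq0}$ be the order at $v$ of the pullback of the ideal of the closure of $Y$. Set
\begin{align*}
h_Y(P)&=\sum_v\la_v(Y,P), & n_Y(P)&=\#\{v \mid \la_v(Y,P)>0\},\\
h_Y^{>M}(P)&=\sum_{\la_v(Y,P)>M}\la_v(Y,P), &
N_Y^{[m]}(P)&=\sum_{\la_v(Y,P)\in\{1,p,\dots,p^m\}}\la_v(Y,P).
\end{align*}
Thus $N_Y^{[0]}(P)$ is the number of transversal intersections.

Constants never depend on $P$ or $v$, and ``almost all $v$'' means all $v$ outside a finite set independent of $P$. The following properties hold up to bounded terms that vanish for almost all $v$, see \cite{Si1}.
\begin{enumerate}
\item[(a)] If $X\subset\PP^N$ and $Y$ is defined by forms $f_j$, then $\la_v(Y,P)=\min_j\ord_vf_j(x)$, where $x$ are coordinates of $P$ with $\min_i\ord_vx_i=0$. In particular, the choice of model is immaterial.
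\item[(b)] For a morphism $\varphi$ we have $\la_v(\varphi^{-1}Y,P)=\la_v(Y,\varphi(P))$.
\item[(c)] The function $\la_v$ increases with $Y$ and is additive under products of ideals. Hence, if the support of $Y$ lies in $Y_1\cup\dots\cup Y_r$, then $\la_v(Y,P)\leq c\max_j\la_v(Y_j,P)$ for a constant $c$.
\end{enumerate}
For an effective Cartier divisor $D$, the function $h_D$ is a Weil height attached to $\mc O(D)$.

\smallskip

Throughout, $A$ is an abelian variety over $K$ of dimension $g\geq 1$ with \emph{no isotrivial factor}. This means that no abelian variety over $k$ has a nonzero homomorphism to $A$ over $\overline K$. The property passes to subvarieties, quotients and isogenous abelian varieties. Fix a symmetric ample line bundle $L$ on $A$, and let $h$ be its canonical height. By the Lang--N\'eron theorem, $A(K)$ is finitely generated and has finitely many points of bounded height, see \cite{Co,La}.

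\subsection{Large multiplicities}

\begin{thm}
\label{thm large}
Let $Y\subsetneq A$ be a closed subscheme and $\ep>0$. There is an integer $M$ such that
\[
h_Y^{>M}(P)\leq\ep h(P)\qquad\text{for all } P\in A(K)\setminus Y.
\]
\end{thm}

Theorem \ref{thm large} is proved in Section \ref{sec large}. Since $h_D\leq Mn_D+h_D^{>M}$, it gives a characteristic $p$ version of the $abc$ theorem of \cite{Bu}.

\begin{cor}
Let $D$ be an ample effective divisor on $A$. There is $c>0$ such that $n_D(P)\geq c\,h(P)$ for all but finitely many $P\in A(K)\setminus D$.
\qed
\end{cor}

\subsection{Greatest common divisors}

Our first main result is the gcd inequality.

\begin{thm}
\label{thm gcd}
Let $Y\subset A$ be a closed subscheme of codimension at least two and $\ep>0$. There is a proper closed subset $Z\subset A$ containing $Y$ such that
\[
h_Y(P)\leq\ep h(P)\qquad\text{for all } P\in A(K)\setminus Z.
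\]
\end{thm}

Theorem \ref{thm gcd} is proved in Section \ref{sec gcd}. By the Mordell--Lang theorem, $Z(K)$ lies in finitely many translates of proper abelian subvarieties. In particular, the exceptions are finite in number if $A$ is geometrically simple.

For a nonzero point $P$ of an elliptic curve over $K$, let $D_P=\sum_v\la_v(0,P)\,v$. The divisors $D_{nP}$ form an elliptic divisibility sequence.

\begin{cor}
\label{cor eds}
Let $E_1,E_2$ be non-isotrivial elliptic curves over $K$. Suppose that $(P_1,P_2)\in E_1(K)\times E_2(K)$ generates a Zariski dense subgroup. Then
\[
\deg\gcd(D_{nP_1},D_{nP_2})=o(n^2)\qquad\text{as } n\to\infty.
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm gcd} to the origin of $E_1\times E_2$. A translate of a proper abelian subvariety contains at most one multiple of $(P_1,P_2)$.
\end{proof}

For independent points on non-isotrivial curves, this answers the question of \cite{Si2} in the negative. It does not decide the weaker lower bound $cn$ conjectured there.

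\subsection{The $abc$ inequality}

Our second main result describes the multiplicities with a divisor.

\begin{thm}
\label{thm abc}
Let $D$ be a reduced effective divisor on $A$ and $\ep>0$. There are an integer $m$ and a proper closed subset $Z\subset A$ containing $D$ such that
\begin{equation}
\label{abc}
N_D^{[m]}(P)\geq h_D(P)-\ep h(P)\qquad\text{for all } P\in A(K)\setminus Z.
\end{equation}
\end{thm}

Vojta's inequality in its usual form is $n_D\geq h_D-\ep h$. It follows from \eqref{abc} when $m=0$.

\begin{thm}
\label{thm one}
Suppose that $g\geq2$, that $D$ is ample and normal with trivial stabilizer group scheme, and that $A$ does not descend to $K^p$. Then \eqref{abc} holds with $m=0$.
\end{thm}

For example, Theorem \ref{thm one} applies to a curve of genus two in its Jacobian, provided that the Jacobian has no isotrivial factor and does not descend to $K^p$. Theorems \ref{thm abc} and \ref{thm one} are proved in Section \ref{sec abc}.

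\begin{Rem}
The powers of $p$ are needed. If $(A,D)$ descends to $K^p$, then the points of $pA(K)$ have coordinates in $K^p$, so their multiplicities are divisible by $p$ for almost all $v$.

Moreover, $m$ must depend on $\ep$. Let $A$ be an elliptic curve of positive rank and $D$ the origin. If $\la_v(0,Q)>0$ at a place of good ordinary reduction, then $\la_v(0,p^jQ)=p^j\la_v(0,Q)$. By Theorem \ref{thm large}, the other places contribute $o(h(Q))$ to $h_D(Q)$. So, for $P=p^jQ$ with $h(Q)$ large, the multiplicities that are at least $p^j$ contribute at least $c\,p^{-j}h(P)$, with $c>0$ independent of $j$.
\end{Rem}

\begin{Rem}
The hypothesis on isotrivial factors cannot be dropped. Let $A$ and an ample $D$ be defined over $k$, and let $Q$ be a nonconstant point. All multiplicities of $p^sQ$ are divisible by $p^s$, so Theorems \ref{thm large} and \ref{thm abc} fail as soon as the multiples of $Q$ are Zariski dense.

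Suppose further that $A$ is a simple surface, and that $A$, $C$ and $Q:C\to A$ are defined over a field with $q_0$ elements, with Frobenius endomorphism $\pi$. The points $\pi^a(\pi^b-1)Q$ are Zariski dense in $Q(C)-Q(C)=A$ and have height $O(q_0^{a+b})$. They meet the origin with multiplicity at least $q_0^a$ at every point of $C(\mathbb F_{q_0^b})$. So Theorem \ref{thm gcd} fails too.
\end{Rem}

\subsection{Tame covers}

Let $X$ be a smooth projective variety over $K$ and $f:X\to A$ a surjective, generically finite, separable morphism. Call $f$ \emph{tame} if, for every prime divisor $E\subset X$ with $\dim f(E)=g-1$, either $f$ is \'etale at the generic point of $E$, or the ramification index along $E$ is not one of $1,p,p^2,\dots$. This holds if $\deg f<p$, or if $f$ is generically Galois of degree prime to $p$. Let $h_X\geq1$ be a Weil height attached to an ample line bundle on $X$.

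\begin{thm}
\label{thm tame}
Let $f$ be tame, $D$ a reduced effective divisor on $X$, and $\ep>0$. There are an integer $m$ and a proper closed subset $Z\subset X$ such that
\[
N_D^{[m]}(P)\geq h_{K_X+D}(P)-\ep h_X(P)-O(1)\qquad\text{for all } P\in X(K)\setminus Z.
\]
\end{thm}

Theorem \ref{thm tame} is deduced from Theorems \ref{thm gcd} and \ref{thm abc} in Section \ref{sec tame}.

\section{Points with coordinates in $K^q$}

\subsection{Components over $K^q$}

Fix $t\in K\setminus K^p$. For $q=p^s$ we have $K=\bigoplus_{j=0}^{q-1}t^jK^q$. For almost all $v$, the function $t-t(v)$ is a uniformizer of the local ring $\mc O_v$.

\begin{lem}
\label{lem comp}
There is a constant $c_q$ such that, for all $v$ and all $x_0,\dots,x_{q-1}\in K^q$,
\[
\min_j\ord_vx_j\ \geq\ \ord_v\Big(\sum_jt^jx_j\Big)-c_q.
\]
\end{lem}

\begin{proof}
After dividing by a $q$-th power, we may assume that the order of the sum lies between $0$ and $q-1$. For almost all $v$ we have $\mc O_v=\bigoplus_jt^j\mc O_v^q$. For each remaining $v$, the two sides are commensurable $\mc O_v^q$-lattices in $K$.
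\end{proof}

Let $X\subset\PP^N$ be a projective variety over $K^q$ and $Y\subset X_K$ a closed subscheme, defined by forms $f_i$. Write $f_i=\sum_jt^jf_{ij}$, where the $f_{ij}$ have coefficients in $K^q$. Let $Y^\flat\subset X$ be the subscheme defined by all the $f_{ij}$. For every $K^q$-scheme $T$,
\begin{equation}
\label{flat}
Y^\flat(T)=\{x\in X(T)\mid x_K\in Y(T_K)\}.
\end{equation}
So $Y^\flat$ is the largest closed subscheme of $X$ whose base change lies in $Y$.

\begin{lem}
\label{lem flat}
Let $R\in X(K^q)$.
\begin{enumerate}
\item[(i)] If $R\notin Y$, then $\la_v(Y,R)\leq\la_v(Y^\flat_K,R)+O(1)$ for all $v$.
\item[(ii)] If $E\subset X$ is a closed subscheme and $R\notin E$, then $\la_v(E_K,R)$ is divisible by $q$ for almost all $v$.
\end{enumerate}
\end{lem}

\begin{proof}
The coordinates of $R$ in property (a) can be chosen in $K^q$. Then (ii) is clear, and (i) follows from Lemma \ref{lem comp} applied to the values $f_{ij}(x)$.
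\end{proof}

\subsection{Verschiebung}

Let $A^{[q]}$ be the abelian variety over $K^q$ obtained from $A$ through the isomorphism $K\to K^q$, $x\mapsto x^q$. Its base change to $K$ is the Frobenius twist $A^{(q)}$. The $s$-fold Frobenius $F:A\to A^{(q)}$ sends $A(K)$ into $A^{[q]}(K^q)$. The $s$-fold Verschiebung $V=V_q:A^{(q)}\to A$ is an isogeny of degree $q^g$ with $VF=[q]$.

Choose a finite set $\Pi_q$ of representatives of $A(K)/qA(K)$. Every $P\in A(K)$ can be written as
\begin{equation}
\label{dec}
P=P_0+V(R),\qquad P_0\in\Pi_q,\quad R\in A^{[q]}(K^q).
\end{equation}

We will use that homomorphisms of abelian varieties descend through purely inseparable extensions of the ground field. This is a special case of Chow's theorem, see \cite{Co}.

\subsection{Two results of Hrushovski}

Let $\Omega$ be a sufficiently saturated and homogeneous elementary extension of the field $K^{\sep}$. Set $A^\sharp=\bigcap_sp^sA(\Omega)$.

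\begin{thm}[\cite{Hr}]
\label{thm Hr}
Let $A$ have no isotrivial factor.
\begin{enumerate}
\item[(i)] For a closed subset $X\subset A$, the Zariski closure of $X(K)$ is a finite union of translates of abelian subvarieties.
\item[(ii)] For a closed subset $X\subset A_\Omega$, the Zariski closure of $X(\Omega)\cap A^\sharp$ is a finite union of translates of abelian subvarieties.
\end{enumerate}
\end{thm}

Part (i) is the Mordell--Lang theorem. Part (ii) expresses the fact that $A^\sharp$ is one-based, which is the main step in the proof of (i); see also \cite[Section 2]{BBP}.

\section{Proof of Theorem \ref{thm large}}
\label{sec large}

\subsection{Reductions}
\label{sec red}

It suffices to prove the inequality with an added $O(1)$, for every $\ep$. Indeed, the inequality without $O(1)$ then holds for all but finitely many $P$, and we can take $M$ larger than all multiplicities of those points.

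We may also replace $K$ by a finite extension $K'$. For $w$ above $v$ we have $\la_w=e_{w/v}\la_v$, and $\sum_we_{w/v}=[K':K]$. So $[K':K]\,h_Y^{>M}(P)$ is at most the corresponding sum over $K'$.

Finally, suppose that nonnegative integers satisfy $\la_v\leq c\,(1+\max_j\mu_{v,j})$ for all $v$. Then, for $M\geq1$,
\begin{equation}
\label{dom}
\sum_{\la_v>2cM}\la_v\ \leq\ 2c\sum_j\ \sum_{\mu_{v,j}>M}\mu_{v,j}.
\end{equation}

\subsection{Isogenies from varieties over $K^q$}

The abelian varieties $A_s$ below are the abelian parts of the Weil restrictions of $A$, cf.\ \cite{BD} and \cite[Section 3]{BBP}.

\begin{lem}
\label{lem tau}
For each $q=p^s$ there are an abelian variety $A_s$ over $K^q$ and an isogeny $\tau_s:(A_s)_K\to A$ such that
\begin{enumerate}
\item[(i)] $qA(K)\subset\tau_s(A_s(K^q))$,
\item[(ii)] $(\ker\tau_s)^\flat$ is the trivial group scheme,
\item[(iii)] $\deg\tau_s\to\infty$ as $s\to\infty$.
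\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{flat}, $H_s=(\ker V_q)^\flat$ is a finite subgroup scheme of $A^{[q]}$. Set $A_s=A^{[q]}/H_s$, and let $\tau_s$ be induced by $V_q$. Part (i) follows from $VF=[q]$. The preimage of $(\ker\tau_s)^\flat$ in $A^{[q]}$ has base change inside $\ker V_q$, so it lies in $H_s$. This proves (ii).

The Verschiebung of $A^{[q]}$ is an isogeny $V':(A^{[pq]})_{K^q}\to A^{[q]}$ over $K^q$, and $V_{pq}=V_q\circ V'_K$. By \eqref{flat}, $V'$ maps $(H_{s+1})_{K^q}$ into $H_s$. Hence $\tau_{s+1}$ factors through $\tau_s$.

If (iii) fails, the varieties $(A_s)_K$ are therefore isomorphic to one abelian variety $A'$ for all large $s$. So $A'$ descends to $K^q$ for every $q$. Over $K^{\sep}$, choose a polarization of $A'$ and a level $\ell$ structure, where $\ell\geq3$ is prime to $p$. Both descend to $(K^{\sep})^q$, because $K^{\sep}$ is purely inseparable over that field. The corresponding point of the fine moduli scheme \cite[Chapter 7]{MFK} is then rational over $\bigcap_q(K^{\sep})^q=k$. Thus $A'$ becomes constant over $K^{\sep}$. This is impossible, since $A'$ is isogenous to $A$.
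\end{proof}

\subsection{The case of cosets}

\begin{lem}
\label{lem origin}
Theorem \ref{thm large} holds if $A$ is geometrically simple and $Y$ is the origin.
\end{lem}

\begin{proof}
Choose an integer $\mu>2/\ep$, and then $s$ with $\deg\tau_s>\mu^g$. Write $B=A_s$ and $\tau=\tau_s$. We have $h^0(B_K,\tau^*L)>\mu^g$, while vanishing to order $\mu$ at the origin imposes at most $\mu^g$ conditions. So there is a divisor $E\in|\tau^*L|$ of multiplicity at least $\mu$ at the origin. For $R'\in B(K)\setminus E$ this gives
\begin{equation}
\label{sesh}
\mu\,h_0(R')\leq h_E(R')+O(1)=h(\tau(R'))+O(1),
\end{equation}
where $h_0$ is $h_Y$ for $Y$ the origin. The set $E(K)$ is finite by Theorem \ref{thm Hr}(i). Hence the outer terms of \eqref{sesh} satisfy the same inequality for all $R'\neq0$.

Write a nonzero $P\in A(K)$ as $P_0+\tau(R)$, with $P_0\in\Pi_q$ and $R\in B(K^q)$. Let $Y_0=\tau^{-1}(-P_0)$. By (b) and Lemma \ref{lem flat}(i),
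\[
\la_v(0,P)\leq\la_v\big((Y_0^\flat)_K,R\big)+O(1).
\]
The difference of two $T$-points of $Y_0^\flat$ is a point of $(\ker\tau)^\flat$, so it is zero. Hence $Y_0^\flat$ is either empty or a single reduced $K^q$-point $y$.

In the first case, $\la_v(0,P)$ is bounded. In the second case, $P=\tau(R')$ with $R'=R-y$, and $\la_v(0,P)\leq\la_v(0,R')+O(1)$. For large $M$, it follows that $\la_v(0,P)\leq2\la_v(0,R')$ whenever $\la_v(0,P)>M$. Thus in both cases
\[
h_0^{>M}(P)\leq\frac2\mu\,h(P)+O(1).\qedhere
\]
\end{proof}

\begin{lem}
\label{lem coset}
Theorem \ref{thm large} holds if the support of $Y_{\overline K}$ is a finite union of translates of abelian subvarieties.
\end{lem}

\begin{proof}
By Section \ref{sec red} and property (c), we may extend $K$ and assume that $Y=a+H$, with $a$ and $H$ defined over $K$. We may also assume that there is an isogeny $(\varphi_j):A/H\to\prod_jB_j$ with geometrically simple $B_j$.

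For $P\notin Y$, let $\overline P\neq0$ be the image of $P-a$ in $A/H$. Then $\la_v(Y,P)=\la_v(0,\overline P)+O(1)$. If all $\varphi_j(\overline P)$ vanish, then $\overline P$ lies in a finite set, and these multiplicities are bounded. Otherwise choose $j$ with $\varphi_j(\overline P)\neq0$. We have $\la_v(Y,P)\leq\la_v(0,\varphi_j(\overline P))+O(1)$, and the height of $\varphi_j(\overline P)$ is $O(h(P)+1)$. Now apply Lemma \ref{lem origin} to $B_j$ and use \eqref{dom}.
\end{proof}

\subsection{$p$-adic limits of points}

Fix an element $\gamma$ of the compact group $\varprojlim A(K)/p^sA(K)$, with representatives $\gamma_s\in A(K)$. Call a field $K_1\supset K$ \emph{admissible} if $K_1=\bigoplus_{j=0}^{p-1}t^jK_1^p$.

\begin{lem}
\label{lem W}
There is a closed subset $W\subset Y$ with the following properties.
\begin{enumerate}
\item[(i)] $W_{\overline K}$ is a finite, possibly empty, union of translates of abelian subvarieties.
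\item[(ii)] If $K_1$ is admissible, $P\in Y(K_1)$, and $P-\gamma_s\in p^sA(K_1)$ for all $s$, then $P\in W(K_1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of $P\in Y(\Omega)$ with $P-\gamma_s\in p^sA(\Omega)$ for all $s$. It is stable under $\operatorname{Aut}(\Omega/K)$. The fixed field of this group is $K$, since $K^{\sep}$ is an elementary substructure of $\Omega$. So the Zariski closure of $\Sigma$ is the base change of a closed subset $W\subset Y$.

If $P_*\in\Sigma$, then $\Sigma-P_*=(Y-P_*)(\Omega)\cap A^\sharp$. Hence (i) follows from Theorem \ref{thm Hr}(ii).

In (ii), replace $K_1$ by an admissible subfield of cardinality $|K|$ over which $P$ and the required division points are defined. The separably closed fields $K^{\sep}\subset K_1^{\sep}$ have the same $p$-basis, so the extension is elementary \cite{De}. Thus $K_1$ embeds in $\Omega$ over $K$, and the image of $P$ lies in $\Sigma$.
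\end{proof}

\begin{lem}
\label{lem ultra}
Let $P_i\in A(K)\setminus Y$ be a sequence converging to $\gamma$. There is a constant $c$ such that, for all large $i$ and all $v$,
\[
\la_v(Y,P_i)\leq c\,\big(1+\la_v(W,P_i)\big).
\]
\end{lem}

\begin{proof}
Suppose not. After passing to a subsequence, we find places $v_i$ such that
\[
\la_{v_i}(Y,P_i)>i\,n_i,\qquad n_i:=1+\la_{v_i}(W,P_i).
\]
Let $K^*$ be the ultrapower of $K$ for a nonprincipal ultrafilter on the set of indices. Let $\mc O\subset K^*$ consist of the $(x_i)$ for which the ultralimit of $\ord_{v_i}(x_i)/n_i$ is not $-\infty$. This is a valuation ring. Its maximal ideal $\mathfrak m$ consists of the elements for which the ultralimit is $+\infty$. A nonzero element of $K$ has bounded order at all places, so $K\subset\mc O$.

Every $x\in K^*$ can be written as $\sum_{j<p}t^jx_j^p$. By Lemma \ref{lem comp}, if $x$ lies in $\mc O$ or in $\mathfrak m$, then so does each $x_j$. Hence the residue field $K_1=\mc O/\mathfrak m$ is admissible.

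Since $A$ is proper, there is a specialization homomorphism $A(K^*)=A(\mc O)\to A(K_1)$, which is the identity on $A(K)$. Let $P$ be the image of $(P_i)$. For each $s$, we have $P_i-\gamma_s\in p^sA(K)$ for large $i$. Hence $P-\gamma_s\in p^sA(K_1)$.

Choose coordinates of $P_i$ normalized at $v_i$ as in (a). They define a point with coordinates in $\mc O$, not all in $\mathfrak m$. All equations of $Y$ take values in $\mathfrak m$ at this point, and some equation of $W$ does not. So $P\in Y(K_1)\setminus W(K_1)$, contrary to Lemma \ref{lem W}.
\end{proof}

\subsection{End of the proof}

Suppose that Theorem \ref{thm large} fails for $Y$ and $\ep$. Then there are $M_i\to\infty$ and $P_i\in A(K)\setminus Y$ with $h_Y^{>M_i}(P_i)>\ep h(P_i)$. By compactness we may assume that $P_i$ converges to some $\gamma$. Take $W$ and $c$ as in Lemmas \ref{lem W} and \ref{lem ultra}. By Lemma \ref{lem coset}, there is $M\geq1$ with $h_W^{>M}\leq\ep h/(2c)$ on $A(K)\setminus W$. For large $i$, inequality \eqref{dom} gives
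\[
h_Y^{>M_i}(P_i)\leq h_Y^{>2cM}(P_i)\leq2c\,h_W^{>M}(P_i)\leq\ep h(P_i).
\]
This contradiction proves Theorem \ref{thm large}.

\section{Proof of Theorem \ref{thm gcd}}
\label{sec gcd}

\subsection{A bound for sections}

We need the following standard estimate with no error term.

\begin{lem}
\label{lem hilb}
Let $X$ be an integral projective $K$-scheme of dimension $e$, and $\mc M$ an ample, globally generated line bundle on $X$ of degree $\delta$. For all $d\geq1$,
\[
\dim_KH^0(X,\mc M^d)\leq\delta\,(d+1)^e.
\]
\end{lem}

\begin{proof}
The case $e=0$ is clear. Otherwise, since $K$ is infinite, $e+1$ general sections of $\mc M$ define a finite morphism $\rho:X\to\PP^e$ of degree $\delta$. Choose a point $y\in\PP^e(K)$ over which $\rho$ is flat.

The norm of a nonzero section $\sigma$ of $\mc M^d$ is a nonzero form of degree $d\delta$. If $\sigma$ lay in $\mathfrak m_y^{d+1}(\rho_*\mc M^d)_y$, this form would vanish at $y$ to order at least $(d+1)\delta$, which is impossible. So $H^0(X,\mc M^d)$ injects into a free $\mc O_y/\mathfrak m_y^{d+1}$-module of rank $\delta$.
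\end{proof}

\subsection{The number of intersection points}

\begin{lem}
\label{lem count}
Let $Y\subset A$ be a closed subscheme of codimension at least two and $\ep>0$. Then $n_Y(P)\leq\ep h(P)$ for all $P\in A(K)$ outside a proper closed subset containing $Y$.
\end{lem}

\begin{proof}
It suffices to prove the inequality with an added $O(1)$, because finitely many points can be put in the closed subset. By (c), we may assume that $Y$ is integral, of dimension $e\leq g-2$. Let $\delta$ be its degree with respect to $L^2$.

Let $q=p^s$ and $B=A^{[q]}$. The polarization $\phi$ of $B_K$ defined by $V^*L$ descends to $K^q$. Let $\mc M$ be the pullback of the Poincar\'e bundle under $(1,\phi):B\to B\times B^\vee$. Since $V^*L$ is symmetric, $\mc M_K\simeq V^*L^2$. This bundle is ample and globally generated. By Riemann--Roch,
\begin{equation}
\label{lower}
\dim_{K^q}H^0(B,\mc M^d)=q^g(2d)^g\,h^0(A,L)\geq q^gd^g.
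\end{equation}

Fix $P_0\in\Pi_q$. Let $X_1,\dots,X_r$ be the reduced irreducible components of $V^{-1}(Y-P_0)$. Since $V$ is finite flat of degree $q^g$, they have dimension $e$, and the sum of their degrees with respect to $\mc M_K$ is at most $q^g\delta$. By Lemma \ref{lem hilb} and $[K:K^q]=q$,
\begin{equation}
\label{upper}
\dim_{K^q}\bigoplus_iH^0(X_i,\mc M_K^d)\leq q\cdot q^g\delta\,(d+1)^e\leq2^g\delta\,q^{g+1}d^{g-2}.
\end{equation}
Let $d$ be the least integer with $d^2>2^g\delta q$. Then $d\leq c\sqrt q$, where $c$ depends only on $g$ and $\delta$. Comparing \eqref{lower} with \eqref{upper}, we find a divisor $E\in|\mc M^d|$, \emph{defined over $K^q$}, such that $E_K$ contains every $X_i$.

Write $P=P_0+V(R)$ as in \eqref{dec}, and suppose that $P\notin P_0+V(E_K)$. For almost all $v$, the inequality $\la_v(Y,P)>0$ implies $\la_v(E_K,R)>0$. By Lemma \ref{lem flat}(ii), it then implies $\la_v(E_K,R)\geq q$. Therefore
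\[
q\,n_Y(P)\leq h_{E_K}(R)+O(1)=2d\,h(P-P_0)+O(1)\leq4d\,h(P)+O(1).
\]
So $n_Y(P)\leq4c\,q^{-1/2}h(P)+O(1)$ outside the union of the finitely many divisors $P_0+V(E_K)$. It remains to take $q$ large.
\end{proof}

\subsection{End of the proof}

By Theorem \ref{thm large}, there is $M\geq1$ with $h_Y^{>M}\leq\ep h/2$. By Lemma \ref{lem count}, we have $n_Y\leq\ep h/(2M)$ outside a proper closed subset. Since $h_Y\leq Mn_Y+h_Y^{>M}$, Theorem \ref{thm gcd} follows.

\section{Proof of Theorems \ref{thm abc}, \ref{thm one} and \ref{thm tame}}
\label{sec abc}

\subsection{Generic multiplicities}

Let $\der_j$, $0\leq j<q$, be the Hasse derivatives of $K$ with respect to $t$. They are $K^q$-linear, satisfy the Leibniz rule, and $\der_i\der_j=\binom{i+j}i\der_{i+j}$ for $i+j<q$. If $t-t(v)$ is a uniformizer and $x\in\mc O_v$, then $(\der_jx)(v)$ is the $j$-th Taylor coefficient of $x$ at $v$.

Let $B=A^{[q]}$. The schemes $B_K$ and $B$ have the same underlying space, and the $\der_j$ act on $\mc O_{B_K}=\mc O_B\otimes_{K^q}K$ through the second factor. For $R\in B(K^q)$ and a function $u$ regular at $R$,
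\begin{equation}
\label{commute}
(\der_ju)(R)=\der_j\big(u(R)\big).
\end{equation}

\begin{lem}
\label{lem prime}
Let $G\subset B_K$ be a prime divisor. There are a closed subset $G'\subsetneq G$ and a number $r\in\{1,p,\dots,q\}$ with the following properties.
\begin{enumerate}
\item[(i)] For almost all $v$, if $R\in B(K^q)\setminus G$ satisfies $\la_v(G,R)>0$ and $\la_v(G',R)=0$, then $\la_v(G,R)\geq r$, with equality when $r<q$.
\item[(ii)] If $r>1$, then the ideal sheaf of $G$ is stable under $\der_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an affine open subset $U$ meeting $G$, on which the ideal of $G$ is generated by a function $u$. Let $r$ be the least $j$ with $1\leq j<q$ and $\der_ju\notin(u)$. If there is no such $j$, put $r=q$.

By the Leibniz rule, the ideal $(u)$ is stable under $\der_j$ for $j<r$. If $r$ were not a power of $p$, some $\binom ri$ with $0<i<r$ would be prime to $p$. Then $\der_r$ would be a multiple of $\der_i\der_{r-i}$, and $\der_ru$ would lie in $(u)$. So $r$ is a power of $p$. Part (ii) follows because $G$ is integral, so that stability can be checked at its generic point.

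Let $G'$ be the union of $G\setminus U$ and, if $r<q$, the zero locus of $\der_ru$ on $G\cap U$. Write $\der_ju=w_ju$ for $j<r$. Spread out $U$, $u$, $\der_ru$ and the $w_j$ over an open subset of $C$. For almost all $v$, a point $R$ as in (i) is then an $\mc O_v$-point of the model of $U$, and $\la_v(G,R)=\ord_vu(R)$. By \eqref{commute}, the function $\der_j(u(R))=w_j(R)u(R)$ vanishes at $v$ for all $j<r$. If $r<q$, then $\der_r(u(R))$ does not vanish at $v$. This proves (i).
\end{proof}

For $P_0\in\Pi_q$, write
\begin{equation}
\label{pull}
V^*(D-P_0)=\sum_ie_iG_i,
\end{equation}
where $D-P_0$ is the translate of $D$ and the $G_i$ are distinct prime divisors. The isogeny $V$ is a purely inseparable isogeny followed by an \'etale one. The pullback of a reduced divisor under an \'etale map is reduced. Under a purely inseparable isogeny, a prime divisor pulls back to a prime divisor multiplied by a divisor of the degree. Hence each $e_i$ is a power of $p$. Let $G_i'$ and $r_i$ be given by Lemma \ref{lem prime}.

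\begin{lem}
\label{lem generic}
There is a closed subset $Y\subset A$ of codimension at least two such that the following holds for almost all $v$ and all $P\in A(K)\setminus D$ with $\la_v(Y,P)=0$.
\begin{enumerate}
\item[(i)] The number $\la_v(D,P)$ is zero, or a power of $p$, or at least $q$.
\item[(ii)] If $e_i=r_i=1$ for all $P_0$ and all $i$, then $\la_v(D,P)\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y(P_0)$ be the union of the $G_i'$ and the pairwise intersections of the $G_i$. Let $Y$ be the union of the sets $P_0+V(Y(P_0))$ over $P_0\in\Pi_q$.

Write $P$ as in \eqref{dec}. For almost all $v$, we have $\la_v(D,P)=\sum_ie_i\la_v(G_i,R)$, and $\la_v(Y,P)=0$ implies $\la_v(Y(P_0),R)=0$. So at most one term of the sum is nonzero. By Lemma \ref{lem prime}, that term equals $e_ir_i$ if $r_i<q$, and is at least $q$ otherwise.
\end{proof}

\subsection{Proof of Theorem \ref{thm abc}}

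By Theorem \ref{thm large}, there is $M=p^m$ with $h_D^{>M}\leq\ep h/2$. Apply Lemma \ref{lem generic} with $q=p^{m+1}$. For almost all $v$, a nonzero multiplicity that is at most $M$ and is not a power of $p$ can occur only if $\la_v(Y,P)>0$. Hence
\begin{equation}
\label{final}
h_D(P)-N_D^{[m]}(P)\leq h_D^{>M}(P)+M\,n_Y(P)+O(1).
\end{equation}
By Lemma \ref{lem count}, we have $n_Y\leq\ep h/(4M)$ outside a proper closed subset. The term $O(1)$ is at most $\ep h/4$ outside a finite set. This proves Theorem \ref{thm abc}.

\subsection{Proof of Theorem \ref{thm one}}

Take $q=p$ and $P_0\in\Pi_p$. The pullback of $D-P_0$ under the \'etale part of $V$ is normal. It is also connected, being ample on a variety of dimension at least two. So it is irreducible, and \eqref{pull} has a single term $eG$.

Suppose that $e>1$ or $r>1$. Then the ideal of $eG$ is stable under $\der_1$: in the first case because $p$ divides $e$, and in the second by Lemma \ref{lem prime}(ii). If such an ideal contains $\sum_{j<p}t^ju_j$ with $u_j\in\mc O_B$, then repeated differentiation shows that it contains each $u_j$. Hence $eG=\Delta_K$ for a divisor $\Delta\subset B$.

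Since $V$ is faithfully flat and $D$ has trivial stabilizer, the stabilizer group scheme of $V^*(D-P_0)$ is $\ker V$. Thus $\ker V=\operatorname{Stab}(\Delta)_K$, and $A$ is the base change of $B/\operatorname{Stab}(\Delta)$. This contradicts the assumption that $A$ does not descend to $K^p$.

So $e=r=1$ for every $P_0$. By Lemma \ref{lem generic}(ii), inequality \eqref{final} holds with $m=0$ and any $M$. We conclude as before from Theorem \ref{thm large} and Lemma \ref{lem count}.

\subsection{Proof of Theorem \ref{thm tame}}
\label{sec tame}

Let $\mc R$ be the ramification divisor of $f$. It is effective and linearly equivalent to $K_X$. Choose a reduced divisor $\Delta\subset A$ containing the image of the support of $D+\mc R$. Then $D+\mc R\leq c\,f^*\Delta$ for some $c$. Write $f^*\Delta=\sum_Ee_EE$. Let $Y\subset A$ be the image of the union of the components $E$ contracted by $f$ and the pairwise intersections of all the components. It has codimension at least two.

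Let $\eta>0$, and take $m$ from Theorem \ref{thm abc} for $\Delta$ and $\eta$. Call $v$ \emph{good} for $P$ if
\[
\la_v(Y,f(P))=0\qquad\text{and}\qquad\la_v(\Delta,f(P))\in\{1,p,\dots,p^m\}.
\]
For almost all good $v$, the point $P$ meets exactly one component $E$, this component is not contracted, and $\la_v(\Delta,f(P))=e_E\la_v(E,P)$. So $e_E$ is a power of $p$. By tameness, $f$ is \'etale at the generic point of $E$. Thus $e_E=1$, and $E$ is not a component of $\mc R$. It follows that
\[
\la_v(D+\mc R,P)=\la_v(D,P)\in\{0,1,p,\dots,p^m\}.
\]
The good places therefore contribute at most $N_D^{[m]}(P)+O(1)$ to $h_{D+\mc R}(P)$.

The other places contribute at most
\[
c\,\Big(h_\Delta(f(P))-N_\Delta^{[m]}(f(P))+p^m\,h_Y(f(P))\Big)+O(1).
\]
By Theorems \ref{thm abc} and \ref{thm gcd}, this is at most $2c\,\eta\,h(f(P))+O(1)$ when $f(P)$ lies outside a proper closed subset of $A$. Since $h(f(P))=O(h_X(P))$, a sufficiently small $\eta$ gives Theorem \ref{thm tame}.

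\end{document}
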